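# The Spectral Gap of Kac's Master Equation for an Arbitrary Collision Geometry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We bound the spectral gap for collision models in which each collision randomizes the velocity vector within a subspace of $\mathbb R^n$. The subspaces may be in any position and may have any dimensions, at least two. We show that the gap on the full orthogonal group is always within an absolute factor of the gap on quartic polynomials. When the collision rates in different directions are comparable, the gap is also comparable to that of an explicit random walk on the set of collisions. As a consequence, for bounded rates, Kac's conjecture holds in a given geometry if and only if it holds for quadratic forms.

## 1. Introduction

We determine, up to constants, the rate of relaxation to equilibrium for a general class of energy conserving random collisions. In Kac's model [K], a collision rotates the velocity vector in a randomly chosen coordinate plane. Kac conjectured that when each particle collides at a rate of order one, the spectral gap is bounded below uniformly in the number of particles. Janvresse [J] proved this. Carlen, Carvalho and Loss [CCL] and Maslen [M] computed the gap exactly, on the sphere and on the rotation group, and found a quartic gap eigenfunction. Momentum conserving collisions were treated in [CCL], [CGL] and [Ca], and lattices in [S].

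More recently, Kim, Quattropani and Sau [KQS] compared the gap for the particle energies on an arbitrary graph with that of the random walk. Caputo, Quattropani and Sau [CQS] showed that on any weighted hypergraph this gap is attained in degree at most two in the energies. Alon and Puder [AP] conjectured a corresponding statement on the whole unitary group, which [CQS] leaves open. For related results on quantum circuits, see [BH].

The work on Kac's model just cited uses the decomposition of the system into particles. One conditions on a particle, or passes to the particle energies. We ask what determines the gap when no such decomposition is available.

Let $V=\mathbb R^n$, $n\ge3$, and let $\nu$ be a finite Borel measure on the subspaces $U\subset V$ of dimension $d_U\ge2$. Let $G$ be $O(n)$ or $SO(n)$, and let $G_U$ be the subgroup fixing $U^\perp$ pointwise. At rate $\nu(dU)$, multiply the state on the left by a Haar distributed element of $G_U$. If $A_U$ denotes averaging over $G_U$, the master equation is
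$$\partial_t f=-Hf,\qquad H=\int (I-A_U)\,d\nu(U).\tag{1.1}$$
Let $\Delta$ be the spectral gap of $H$ on $L^2(G)$.

The first column of the matrix performs a collision process on the sphere $S^{n-1}$. This process is the same for both choices of $G$, and its gap is at least $\Delta$. Coordinate planes give Kac's model. For Boltzmann collisions, $V$ is the space of velocities of total momentum zero, and $U$ is the space of relative velocities of a pair. If Haar measure on each $G_U$ is replaced by a symmetric law with gap at least $\gamma_0$ on $L^2(G_U)$, the new generator lies between $\gamma_0H$ and $2H$. Our bounds therefore cover such scattering laws too.

Let $\Delta^{(2k)}$ be the gap on homogeneous polynomials of degree $2k$ in the matrix entries. Throughout, $c$ and $C$ denote positive absolute constants, and $a\lesssim b$ means $a\le Cb$. The first theorem reduces the problem to degree four.

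**Theorem 1.1.** *For every $n\ge3$, every $\nu$, and $G=O(n)$ or $SO(n)$,*
$$c\,\Delta^{(4)}\le\Delta\le\Delta^{(4)}.$$

The second theorem expresses the gap through the angles between the subspaces. Let $\Pi_U$ be the orthogonal projection onto $U$, and put
$$L=\int\Pi_U\,d\nu(U).$$
For a unit vector $u$, the number $\langle u,Lu\rangle$ is the collision rate in the direction $u$. Let $\lambda$ and $\Lambda$ be the least and greatest eigenvalues of $L$. We assume $\lambda>0$, since otherwise all the gaps vanish, and put $\kappa=\Lambda/\lambda$.

The *overlap walk* jumps from $U$ to $U'$ at rate $d_U^{-1}\operatorname{tr}(\Pi_U\Pi_{U'})\,\nu(dU')$. It is reversible for the measure $d_U\,\nu(dU)$, with Dirichlet form
$$\mathcal D(s)=\frac12\iint\operatorname{tr}(\Pi_U\Pi_{U'})\,|s_U-s_{U'}|^2\,d\nu\,d\nu.\tag{1.2}$$
Let $\theta$ be the minimum of $\lambda$ and the spectral gap of this walk. Finally, let $\delta$ be the gap of the process on the sphere, restricted to quadratic forms.

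**Theorem 1.2.** *For $G=O(n)$,*
$$c\,\kappa^{-1}\theta\le\Delta\le\delta\le C\kappa^2\theta.$$
*The gap of the process on the sphere lies between $\Delta$ and $\delta$, and so obeys the same bounds.*

Thus, when $\kappa$ is bounded, the relaxation of every observable is governed by one scalar random walk. This answers Kac's question in every geometry.

**Theorem 1.3.** *Let $G=O(n)$ and $\Lambda\le1$. Then $\Delta\ge c\delta^4$ and $\Delta\ge c\theta^2$. For any family of such models, the following are equivalent: $\inf\Delta>0$; the gaps on the spheres are bounded below; $\inf\delta>0$; $\inf\theta>0$.*

For example, $(\frac12+\varepsilon)n$ planes, drawn at random once and for all, give a gap of the same order as Kac's $\binom n2$ coordinate planes. Fewer than $n/2$ planes cannot even span $V$.

These results have limits. They give the order of the gap and not its value, and we have not optimized the constants. We do not know whether $\Delta\ge c\delta$ holds with no dependence on $\kappa$. Rotations through one fixed angle are not covered; for $n=3$ they lead to the spectral gap problem for finitely many rotations [BG].

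In place of the induction on the number of particles in [CCL], we use an induction on the degree. A slowly relaxing tensor defines a density matrix. We pass to a marginal on a small fraction of its slots, as in de Finetti's theorem [DF], and measure the distance from equilibrium by a quantum $\chi^2$ divergence [T]. Each step lowers the degree by a power of $n$, so an absolute number of steps suffices. The gain comes from a bound on an average of conditional expectations, which plays the part of the bound on the operator $P$ in [CCL]. That bound rests on a Casimir operator argument of the kind used in [CLL] and [BCLM].

The paper is organized as follows. Section 2 contains an estimate valid for all $\nu$. Section 3 reduces the inductive step to a problem about sampling without replacement, which Section 4 solves, proving Theorem 1.1. Section 5 analyzes tensors of degree four and proves Theorems 1.2 and 1.3. Section 6 gives examples.

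## 2. General Features

The operators $A_U$ and $H$ act in every orthogonal or unitary representation of $G$. We write
$$\mathcal E(\varphi)=\langle\varphi,H\varphi\rangle=\int\|\varphi-A_U\varphi\|^2\,d\nu.$$
An equivariant linear map of norm $b$ commutes with each $A_U$, so it multiplies $\mathcal E$ by at most $b^2$. Norms of tensors and matrices are Hilbert–Schmidt norms.

By the Peter–Weyl theorem, $\Delta$ is the infimum of the eigenvalues of $H$ in the nontrivial irreducible representations. Likewise, $\Delta^{(2k)}$ is the least eigenvalue on the orthogonal complement of the invariants in $V^{\otimes2k}$, and $\delta$ is the least eigenvalue on traceless symmetric matrices. Tensoring with the identity matrix embeds $V^{\otimes 2k}$ in $V^{\otimes(2k+2)}$. We have
$$\Delta\le\Delta^{(2k)}\le\delta\le3\lambda.\tag{2.1}$$
For the last inequality, take a unit vector $u$ with $Lu=\lambda u$, and let $S=uu^T-I/n$. Then $\|S\|^2\ge2/3$, while $\|S-A_US\|^2\le1-|\Pi_{U^\perp}u|^4\le2|\Pi_Uu|^2$.

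Put $\ell_U=\operatorname{tr}(L^{-1}\Pi_U)$, so that $\ell_U\le d_U/\lambda$ and $\int\ell_U\,d\nu=n$. Define a random oriented plane $E$ by choosing $U$ with law $\ell_U\,\nu(dU)/n$, and then choosing $E$ uniformly in $U$. We write $\mathbb E$ for the expectation over $E$.

The plane $E$ need not be isotropically distributed. The next lemma says that slowly varying quantities see it as if it were.

**Lemma 2.1.** *Let $W$ be an orthogonal or unitary representation of $G$, and let $T:V\to W$ be real linear, with $G$ acting by $T\mapsto gTg^{-1}$. Put $|||T|||^2=\frac n2\,\mathbb E\|T\Pi_E\|^2$. Then*
$$\Big|\,|||T|||-\|T\|\,\Big|\le2\sqrt{\mathcal E(T)/\lambda}.$$

**Proof.** Regard $W$ as a real Hilbert space. We have $|||T|||^2=\int\ell_Ud_U^{-1}\|T\Pi_U\|^2\,d\nu$. Put
$$T_U=A_UT,\qquad D_U=T-T_U,\qquad t_U=d_U^{-1}\|T_U\Pi_U\|^2,\qquad a^2=\int\ell_Ut_U\,d\nu.$$
Since $\ell_U/d_U\le1/\lambda$, the triangle inequality gives $\big|\,|||T|||-a\,\big|\le\sqrt{\mathcal E(T)/\lambda}$.

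The symmetric matrix $T_U^TT_U$ commutes with $SO(U)$, so $\Pi_UT_U^TT_U=t_U\Pi_U$. Hence
$$\ell_Ut_U=\langle T_U\Pi_UL^{-1},T_U\rangle=\langle T\Pi_UL^{-1},T\rangle-\langle D_U,TL^{-1}\Pi_U\rangle-\langle T_U\Pi_UL^{-1},D_U\rangle.$$
The first term on the right integrates to $\|T\|^2$. For the other two, note that
$$\int\|TL^{-1}\Pi_U\|^2d\nu=\operatorname{tr}(TL^{-1}T^T)\le\frac{\|T\|^2}\lambda,\qquad\|T_U\Pi_UL^{-1}\|^2=t_U\operatorname{tr}(\Pi_UL^{-2})\le\frac{t_U\ell_U}\lambda.$$
The Schwarz inequality now gives $|a^2-\|T\|^2|\le(a+\|T\|)\sqrt{\mathcal E(T)/\lambda}$, and the lemma follows. ∎

## 3. Reduction of the Degree

We recall the description of the irreducible representations of $G$; see [GW]. Each has the form $W\otimes\chi$, where $\chi$ is $1$ or $\det$, and $W\subset V_{\mathbb C}^{\otimes R}$ is generated by a highest weight vector
$$\psi=\bigotimes_j\,(z_1\wedge\dots\wedge z_{c_j}).\tag{3.1}$$
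Here the $z_i$ are orthonormal and span an isotropic subspace. The $c_j\le n/2$ are the column lengths of a Young diagram with $R$ boxes. We call $R$ the *degree*. Every irreducible constituent of $V^{\otimes2k}$ has degree at most $2k$.

Write $u\wedge w=uw^T-wu^T$. If the diagram has row lengths $R_i$, then the Casimir operator $\mathcal C=-\sum_{i<j}(e_i\wedge e_j)^2$ acts on $W$ as the scalar
$$\sum_iR_i(R_i+n-2i).\tag{3.2}$$

Fix such a representation with $R\ge1$, and a unit vector $f$ in it with $Hf=\mu f$. Let $\rho=ff^*$. Its average $\sigma$ over $G$ is the normalized projection onto $W$, by Schur's lemma.

For an oriented plane $E$ with orthonormal basis $u,w$, the matrix $J_E=-i\,u\wedge w$ has eigenvalues $0,\pm1$. Its copies in the $R$ slots commute. In any state they therefore have a joint law, that of a random vector $\xi\in\{0,\pm1\}^R$. Let $p$ be this law in the state $\rho$, averaged over the random plane $E$ of Section 2. Let $q$ be the law in the state $\sigma$, which does not depend on $E$. Put
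$$S=\sum_a\xi_a,\qquad N=\sum_a\xi_a^2,\qquad m=\frac{2R}n=E_qN.$$

**Lemma 3.1.** *We have $P_p(S\ne0)\le(\mu/\lambda)\min(1,m)$. If $\mu\le\lambda/4$, then $E_pN\ge m\,(1-2\sqrt{\mu/\lambda})^2$.*

**Proof.** Let $E\subset U$ and $f_U=f-A_Uf$. The spectral projection onto $S\neq0$ annihilates $A_Uf$, and it is bounded both by $I$ and by $N=\sum_a\Pi_E^{(a)}$. The mean of $\Pi_E$ over the planes in $U$ is $2\Pi_U/d_U$. Therefore
$$P_p(S\ne0)\le\frac1n\int\ell_U\min\Big(1,\frac{2R}{d_U}\Big)\|f_U\|^2\,d\nu\le\frac{\min(n,2R)}{n\lambda}\,\mu.$$
For the second claim, let $Tz$ be the contraction of $f$ with $z$ in slot $a$. Then $\|T\|=1$, $\mathcal E(T)=\mu$, and $P_p(\xi_a\ne0)=\mathbb E\|T\Pi_E\|^2$. Apply Lemma 2.1 and sum over $a$. ∎

For $1\le k\le R$, sample $k$ of the $R$ coordinates of $\xi$, in order and without replacement. Define
$$\chi_k^2=\sup_h\frac{(E_ph-E_qh)^2}{E_qh^2},$$
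where $h$ runs over the real functions of the sample with $E_qh^2>0$.

**Lemma 3.2.** *For $1\le k\le R$,*
$$\mu\gtrsim\Delta^{(2k)}\min(1,n\chi_k^2).$$

**Proof.** Let $\rho_k$ and $\sigma_k$ be the partial traces of $\rho$ and $\sigma$ onto an ordered $k$-tuple of slots, averaged over all such tuples. Since $\rho\le(\dim W)\sigma$, the support of $\rho_k$ lies in that of $\sigma_k$. Taking inverses on the latter, define
$$y=\sigma_k^{-1/4}\rho_k\,\sigma_k^{-1/4}\in\operatorname{End}(V_{\mathbb C}^{\otimes k})\cong V_{\mathbb C}^{\otimes2k}.$$
The average of $y$ over $G$ is $\sigma_k^{1/2}$, which has norm one. Put $y_0=y-\sigma_k^{1/2}$.

*Step 1: $y$ relaxes slowly.* Let $f_U=f-A_Uf$. In the order of Hermitian matrices,
$$\int_{G_U}(gf)(gf)^*\,dg\ \ge\ (A_Uf)(A_Uf)^*\ \ge\ \rho-f_Uf^*-ff_U^*.$$
Integrating over $U$ gives $H\rho\le2\mu\rho$, where $H$ now acts in the conjugation representation. The linear map $\rho\mapsto y$ is equivariant and preserves positivity. Hence $Hy\le2\mu y$ and $y\ge0$. Taking the trace against $y$,
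$$\Delta^{(2k)}\|y_0\|^2\le\mathcal E(y)\le2\mu\,(1+\|y_0\|^2).$$
We may assume that $\Delta^{(2k)}>0$ and $\mu\le\Delta^{(2k)}/4$. Then $\|y_0\|\le1$, and so
$$\mathcal E(y)\le4\mu,\qquad\|y_0\|^2\le4\mu/\Delta^{(2k)}.\tag{3.3}$$

*Step 2: a typical plane sees little of $y_0$.* Let $K_E\subset G$ be the subgroup fixing $E$ pointwise, and let $P_E$ be the projection onto its invariants. Define
$$Tz=\sum_{j=1}^n\big((z\wedge e_j)\,\mathcal C^{-1/2}y_0\big)\otimes e_j,$$
with $\mathcal C^{-1/2}=0$ on $\ker\mathcal C$. The map $y_0\mapsto T$ is equivariant and has norm at most $\sqrt2$.

Let $\mathcal C_{E^\perp}$ be the Casimir operator of $SO(E^\perp)$. Using a basis adapted to $E$, we find
$$\|T\Pi_E\|^2\ge\langle y_0,(\mathcal C-\mathcal C_{E^\perp})\,\mathcal C^{-1}y_0\rangle\ge\|P_Ey_0\|^2.$$
To justify the second inequality, note that on $(\ker\mathcal C)^\perp$ the operator in the middle is nonnegative, commutes with $P_E$, and is the identity on the range of $P_E$. The component of $y_0$ in $\ker\mathcal C$ is zero if $G=SO(n)$. If $G=O(n)$, it transforms by $\det$, and $P_E$ annihilates it because $K_E$ contains a reflection.

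Lemma 2.1, (2.1) and (3.3) now give
$$n\,\mathbb E\|P_Ey_0\|^2\lesssim\|y_0\|^2+\frac{\mathcal E(y)}\lambda\lesssim\frac\mu{\Delta^{(2k)}}.\tag{3.4}$$

*Step 3: comparison with $\chi_k^2$.* Given $h$, put $h_E=h(J_E^{(1)},\dots,J_E^{(k)})$ and $b_E=\sigma_k^{1/4}h_E\,\sigma_k^{1/4}$. Then $b_E$ is invariant under $K_E$, and
$$\|b_E\|^2=\operatorname{tr}(\sigma_k^{1/2}h_E\,\sigma_k^{1/2}h_E)\le\operatorname{tr}(\sigma_kh_E^2)=E_qh^2.$$
Moreover,
$$E_ph-E_qh=\mathbb E\langle y_0,b_E\rangle=\mathbb E\langle P_Ey_0,b_E\rangle.$$
Hence $\chi_k^2\le\mathbb E\|P_Ey_0\|^2$, and (3.4) completes the proof. ∎

## 4. Analysis of the Sampling Problem

We must show that a small sample distinguishes $p$ from $q$. We use two classical inequalities.

- Rosenthal's inequality [R]: a sum $X$ of independent centered variables, each bounded by $2$, satisfies $EX^8\lesssim(1+EX^2)^4$.
- Hoeffding's comparison [H, Theorem 4]: the mean of a continuous convex function of the sum of a sample is no larger without replacement than with replacement.

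We write $(x)_r=x(x-1)\cdots(x-r+1)$.

**Lemma 4.1.** *Let $v=E_qS^2$. Then*
$$v\ge\max\Big(\frac Rn,\frac{4R^2}{n^3}\Big),\qquad E_q(N)_r\lesssim m^r\quad(r\le4),\qquad E_qS^8\lesssim(1+v)^4.$$

**Proof.** By invariance, $\binom n2v$ equals (3.2). The diagram has at most $n/2$ rows, of nonincreasing lengths. So $\sum R_i^2\ge\max(R,2R^2/n)$, and Chebyshev's sum inequality gives $\sum R_i(n-2i)\ge R(n/2-1)$. This proves the first claim.

The state $\sigma$ is the average of the pure states $g\psi$, with $\psi$ as in (3.1). Equivalently, we may fix $\psi$ and take the basis $u,w$ of $E$ to be a uniformly random orthonormal pair. Condition on $u,w$. The columns in (3.1) then give independent contributions $(S_j,N_j)$ to $(S,N)$.

Let $B_j$ be the projection onto the span of $z_1,\dots,z_{c_j}$, and let $B=\sum_jB_j$, so that $\operatorname{tr}B=R$. The conditional generating function of $N_j$ is $\det(I+(t-1)B_j\Pi_E)$. Thus $N$ is conditionally a sum of independent Bernoulli variables, with mean
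$$\bar N=\langle u,Bu\rangle+\langle w,Bw\rangle.$$
Its $r$th conditional factorial moment is therefore at most $\bar N^r$. For a unit vector $z$ we have $\big\||\langle z,u\rangle|^2\big\|_{L^4}\lesssim1/n$. Diagonalizing $B$ gives $\|\bar N\|_{L^4}\lesssim m$, which proves the second claim.

By antisymmetry, $|S_j|\le\min(1,N_j)$. So the conditional variance of $S$ is at most $\bar N$. If $\bar S$ is the conditional mean of $S$, Rosenthal's inequality gives
$$E(S-\bar S)^8\lesssim(1+m)^4\lesssim(1+v)^4.$$
Finally, $\bar S=\operatorname{tr}(BJ_E)$ is a real linear function of $u\wedge w$. For independent standard Gaussian vectors, $g_1\wedge g_2$ has the law of $a\,u\wedge w$, with $a>0$ independent of $u,w$. Gaussian hypercontractivity in degree two gives
$$Ea^8\,E\bar S^8\lesssim(Ea^2)^4(E\bar S^2)^4.$$
Since $(Ea^2)^4\le Ea^8$ and $E\bar S^2\le v$, we obtain $E\bar S^8\lesssim v^4$. ∎

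**Lemma 4.2.** *Put $R_*=\min(R,n^2)$. There is an absolute constant $\varepsilon_0>0$ such that if $\mu\le\varepsilon_0\lambda$, then $R\ge2$, and*

*(a) $\chi_k^2\gtrsim(k/R_*)^8$ whenever $4\le k\le R_*$;*

*(b) $\chi_2^2\gtrsim1/n$ if $R\le8$.*

**Proof.** For small $\varepsilon_0$, Lemma 3.1 gives
$$E_pN\ge m/2,\qquad P_p(S\ne0)\le\varepsilon_0\min(1,m).\tag{4.1}$$
These are incompatible when $R=1$, since then $N=|S|$.

For (b), take $h=\frac R2(\xi_1^2+\xi_2^2)+R(R-1)\xi_1\xi_2$, where $\xi_1,\xi_2$ denote the two sampled values. Under any law, $Eh=ES^2$. Hence $E_ph\le64\varepsilon_0m\le m/4$, whereas $E_qh=v\ge m/2$. Also $E_qh^2\lesssim P_q(\xi_1\neq0)=2/n$. Thus $\chi_2^2\gtrsim nm^2\gtrsim1/n$.

For (a), put $s=k/R$ and $Q=R_*/k\ge1$. Let $S'$ and $N'$ be the sums of $\xi_a$ and $\xi_a^2$ over the sample. Fix an absolute constant $c_0\le1$ so small that $E_q(N)_2\le m/8$ whenever $m\le c_0$. We distinguish two cases.

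*Case 1: $m\le c_0$.* Here $R_*=R$, and we count pairs. If $N=1$, then $S\ne0$. Since $(N)_2\ge N-1_{\{N=1\}}$, it follows from (4.1) that $E_p(N)_2\ge m/4$.

Take $h=(N')_2$. Under any law,
$$E(N')_r=\frac{(k)_r}{(R)_r}E(N)_r,$$
and the ratio is at most $s^r$. For $r=2$ it is at least $s^2/2$. Therefore $E_ph-E_qh\ge s^2m/16$. Since $h^2=(N')_4+4(N')_3+2(N')_2$, Lemma 4.1 gives $E_qh^2\lesssim s^2m^2$. Thus $\chi_k^2\gtrsim s^2\ge Q^{-8}$.

*Case 2: $m>c_0$.* Now $v\gtrsim1$ and $R_*\gtrsim n$. By Lemma 4.1, $E_qS^4\lesssim v^2$. So there is an absolute $\varepsilon>0$ such that the nonnegative function
$$\phi=(1-\varepsilon S^2/v)^2$$
has $E_q\phi\le1-\varepsilon$. On the other hand, $E_p\phi\ge P_p(S=0)\ge1-\varepsilon/2$, provided that $\varepsilon_0\le\varepsilon/2$. It therefore suffices to construct an unbiased estimator $h$ of $\phi$ with $\|h\|_{L^2(q)}\lesssim Q^4$.

For $w=2,4$, expand $S^w$ into sums over $r\le w$ distinct indices. Replace each such sum by the corresponding sum over the sample, multiplied by $(R)_r/(k)_r\lesssim s^{-w}$. This gives an unbiased estimator of $S^w$, and hence an estimator $h$ of $\phi$.

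Every power sum of the sample equals $S'$ or $N'$. So each sum over distinct sampled indices is a combination, with bounded coefficients, of monomials $S'^{\,i}N'^{\,j}$ with $i+2j\le w$. With $\tau=s\sqrt v$, we obtain
$$|h|\lesssim1+\sum_{w=2,4}\ \sum_{i+2j\le w}\tau^{-w}|S'|^iN'^{\,j}.\tag{4.2}$$

Apply Hoeffding's comparison and Rosenthal's inequality conditionally on $\xi$, and then Lemma 4.1. This gives, under $q$,
$$\|S'\|_8\lesssim\tau+\sqrt{1+sm},\qquad\|N'\|_4\lesssim1+sm.$$
The lower bounds for $v$ in Lemma 4.1 give
$$\frac{sm}{\tau^2}=\frac{Rm}{kv}\le2Q,\qquad\tau^2\ge\frac{k^2}{nR_*}\gtrsim Q^{-2}.$$
Hence $\|S'\|_8\lesssim Q\tau$, $\|N'\|_4\lesssim(Q\tau)^2$, and $1\lesssim Q\tau$. By Hölder's inequality, each term in (4.2) has $L^2(q)$ norm at most $CQ^4$, as required. ∎

**Proof of Theorem 1.1.** The upper bound is part of (2.1). Let $\gamma(d)$ be the infimum of the eigenvalues of $H$ in the nontrivial irreducible representations of degree at most $d$. Then $\Delta=\gamma(\infty)$ and $\Delta^{(2k)}\ge\gamma(2k)$.

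An eigenvalue $\mu>\varepsilon_0\lambda$ satisfies $\mu\gtrsim\Delta^{(2k)}$ for every $k$, by (2.1). This covers the representation $\det$ of $O(n)$, for which $\mu$ is the total mass of $\nu$ and hence at least $\lambda$. For all remaining eigenvalues we may use Lemma 4.2.

If $R\le8$, Lemmas 3.2 and 4.2(b) give $\mu\gtrsim\Delta^{(4)}$. Therefore $\gamma(8)\gtrsim\Delta^{(4)}$.

If $R>8$, take $k=\max(4,\lfloor n^{-1/8}R_*/2\rfloor)$. Then $4\le k\le R_*$ and $k/R_*\ge n^{-1/8}/4$. Lemma 4.2(a) gives $n\chi_k^2\gtrsim1$, and Lemma 3.2 gives $\mu\gtrsim\gamma(2k)$. Consequently, for $8\le d\le\infty$,
$$\gamma(d)\gtrsim\gamma\Big(\max\big(8,\ n^{-1/8}\min(d,n^2)\big)\Big).$$
Sixteen applications lead from $d=\infty$ to $d=8$. ∎

## 5. Analysis of the Quartic Tensors

In this section $G=O(n)$. We attach to a slowly relaxing tensor a function on the set of collisions, and show that this function varies slowly for the overlap walk. The definition of $\theta$ gives
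$$\theta\int d_U\,\|s_U-\bar s\|^2\,d\nu\le\mathcal D(s)\tag{5.1}$$
for functions $s$ with values in any Hilbert space. Here $\bar s$ is the mean for the measure $d_U\,\nu(dU)$.

**Lemma 5.1.** $\Delta^{(2)}\gtrsim\theta/\kappa$.

**Proof.** Let $M$ be a traceless matrix with $\|M\|=1$, and put $s_U=\operatorname{tr}(\Pi_UM)/d_U$. Then $A_UM=s_U\Pi_U+\Pi_{U^\perp}M\Pi_{U^\perp}$. So both $(M-s_U)\Pi_U$ and $\Pi_U(M-s_U)$ have norm at most $\|M-A_UM\|$. The identity
$$(s_U-s_{U'})\Pi_U\Pi_{U'}=\Pi_U(M-s_{U'})\Pi_{U'}-\Pi_U(M-s_U)\Pi_{U'}$$
gives $\mathcal D(s)\le2\Lambda\,\mathcal E(M)$. By (5.1),
$$\lambda\le\lambda\|M-\bar s\|^2\le\int\|(M-\bar s)\Pi_U\|^2\,d\nu\le2\mathcal E(M)+\frac{4\Lambda}\theta\,\mathcal E(M).$$
Since $\theta\le\Lambda$, the lemma follows. ∎

For $\varphi\in V^{\otimes4}$ and a unit vector $u$, let $\varphi_u$ be the contraction with $u$ in slot $1$. For $b=2,3,4$, let $\varphi_u^b\in V\otimes V$ be the contraction with $u$ in slots $1$ and $b$. For an orthonormal pair $u,a$, define
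$$\Gamma^b_\varphi(u,a)=\Pi_{u^\perp}\varphi_u^b\,\Pi_{u^\perp}+\langle a,\varphi_u^b\,a\rangle\,uu^T,$$
and put $\Gamma_\varphi=(\Gamma^2_\varphi,\Gamma^3_\varphi,\Gamma^4_\varphi)$. This is linear in $\varphi$, and $\|\Gamma_\varphi(u,a)\|\lesssim\|\varphi_u\|$.

We write $u^{(b)}M$ for the tensor in slots $2,3,4$ with $u$ in slot $b$ and $M$ in the other two. Let $r_u$ be the reflection in $u^\perp$, and put
$$\eta_\varphi(u,a)=\|(u\wedge a)\varphi\|+\|\varphi-r_u\varphi\|.$$
Here $u\wedge a$ acts as an element of the Lie algebra, and $r_u$ as an element of the group.

**Lemma 5.2.** *(a) If $\varphi$ is invariant under $O(U)$, then $\Gamma_\varphi(u,a)$ is the same for all orthonormal pairs in $U$. For such pairs, $\varphi_u=\sum_bu^{(b)}\Gamma^b_\varphi(u,a)$.*

*(b) Let $u,a$ and $v,w$ be orthonormal pairs, and let $X=v\wedge w$. For every $\varphi$,*
$$|Xu|\;\|\Gamma_\varphi(u,a)-\Gamma_\varphi(v,w)\|\lesssim|Xu|\,\big(\eta_\varphi(u,a)+\eta_\varphi(v,w)\big)+\|(u\wedge Xu)\varphi\|.$$

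**Proof.** (a) By the first fundamental theorem for $O(U)$ [GW], the invariant tensors on $U$ are spanned by pairings. Hence there are $O(U)$-invariant matrices $M^b$ such that $\varphi_u=\sum_bu^{(b)}M^b$ for all $u\in U$.

In $\varphi_u^b$, the terms with index $b'\ne b$ contain a factor $u$. They are killed by compression to $u^\perp$. Since $M^b$ is scalar on $U$ and preserves $U^\perp$, it follows that $\Gamma^b_\varphi(u,a)=M^b$.

(b) We use two elementary moves.

First, suppose that $u,a$ and $u',a'$ span the same plane $E$. The distance from $\varphi$ to its $O(E)$-average is at most $\eta_\varphi(u,a)$. Applying (a) to that average gives
$$\|\Gamma_\varphi(u,a)-\Gamma_\varphi(u',a')\|\lesssim\eta_\varphi(u,a).\tag{5.2}$$

Second, let $a$ and $a'$ be unit vectors orthogonal to $u$. Put $Z=a\wedge a'=\pm[u\wedge a,u\wedge a']$. For some $|t|\le\pi/2$, the rotation $e^{tZ}$ fixes $u$ and takes $a$ to $\pm a'$. Therefore
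$$\|\Gamma_\varphi(u,a)-\Gamma_\varphi(u,a')\|\lesssim\|Z\varphi\|\lesssim\|(u\wedge a)\varphi\|+\|(u\wedge a')\varphi\|.\tag{5.3}$$

We may assume $Xu\ne0$. The vector $z=Xu/|Xu|$ is orthogonal to $u$ and lies in the span of $v,w$. Complete it to an orthonormal basis $z,z'$ of that span. Now follow the chain
$$(u,a)\to(u,z)\to(z,u)\to(z,z')\to(v,w),$$
using (5.3), (5.2), (5.3) and (5.2) in turn. Since $z\wedge z'=\pm X$, the total error is at most a constant times $\eta_\varphi(u,a)+\eta_\varphi(v,w)+\|(u\wedge z)\varphi\|$. Multiply by $|Xu|$. ∎

**Lemma 5.3.** $\Delta^{(4)}\gtrsim\theta/\kappa$.

**Proof.** The orthogonal complement of the traceless tensors in $V^{\otimes4}$ is a sum of equivariant images of $V\otimes V$. By Lemma 5.1, it suffices to consider a traceless unit tensor $f$. Put $\mu=\mathcal E(f)$, $f_U=f-A_Uf$ and $\eta=\eta_f$.

Let $\beta$ be the measure on triples $(U,u,a)$ under which $U$ has measure $d_U\,\nu(dU)$, and $u,a$ is a uniform orthonormal pair in $U$. Then
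$$\int uu^T\,d\beta=\int aa^T\,d\beta=L.$$
On $V^{\otimes4}$, put $N_u=\sum_{j=1}^4(uu^T)^{(j)}$ and $O_u=(I-r_u)/2$. The operator $O_u$ is a projection, and
$$O_u\le N_u,\qquad-(u\wedge a)^2\le4(N_u+N_a).\tag{5.4}$$
For $u,a\in U$, both $O_u$ and $u\wedge a$ annihilate $A_Uf$. Applying (5.4) to $f_U$ and averaging over the pair, we get
$$\int\eta^2\,d\beta\lesssim\mu.\tag{5.5}$$

Let $\Gamma_U$ be the value given by Lemma 5.2(a) for the tensor $A_Uf$. By linearity,
$$\int\|\Gamma_f(u,a)-\Gamma_U\|^2\,d\beta\lesssim\int\|(f_U)_u\|^2\,d\beta\le\mu.\tag{5.6}$$

Next we bound the last term in Lemma 5.2(b). As matrices, $(X-r_uXr_u)/2=\pm\,u\wedge Xu$. On $V^{\otimes4}$ this element of the Lie algebra acts as $O_uX+r_uXO_u$. Hence
$$\|(u\wedge Xu)f\|\le\|O_uXf\|+\|XO_uf\|.$$
By (5.4), $\int O_u\,d\beta\lesssim\Lambda$ and $\int X^*X\,d\beta\lesssim\Lambda$. Together with (5.5), this gives
$$\iint\|(u\wedge Xu)f\|^2\,d\beta\,d\beta\lesssim\Lambda\mu.\tag{5.7}$$

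Now $|\langle u,v\rangle|\le|Xu|$. The integral of $|Xu|^2$ over either pair, with the other pair fixed, is at most $2\Lambda$. Lemma 5.2(b) and (5.5)–(5.7) therefore yield
$$2\mathcal D(\Gamma)=\iint\langle u,v\rangle^2\,\|\Gamma_U-\Gamma_{U'}\|^2\,d\beta\,d\beta\lesssim\Lambda\mu.$$
By (5.1), there is a fixed triple $\bar\Gamma$ with $\int\|\Gamma_U-\bar\Gamma\|^2\,d\beta\lesssim\Lambda\mu/\theta$.

Let $F=\sum_bI^{(1b)}\otimes\bar\Gamma^b$, where the identity matrix occupies slots $1$ and $b$. Since $f$ is traceless, it is orthogonal to $F$, so $\|f-F\|\ge1$. By Lemma 5.2(a), for $u\in U$,
$$(f-F)_u=(f_U)_u+\sum_bu^{(b)}(\Gamma_U^b-\bar\Gamma^b).$$
Consequently,
$$\lambda\le\lambda\|f-F\|^2\le\int\|(f-F)_u\|^2\,d\beta\lesssim\mu+\frac{\Lambda\mu}\theta\lesssim\frac{\Lambda\mu}\theta.\qquad∎$$

**Proof of Theorem 1.2.** The lower bound follows from Theorem 1.1 and Lemma 5.3. The statement about the sphere holds because functions on the sphere are functions on $G$, and they include the quadratic forms.

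It remains to show that $\delta\lesssim\kappa^2\theta$. If $\theta=\lambda$, this follows from (2.1). Otherwise, given $\theta'>\theta$, choose a real function $s$ with
$$\int d_Us_U\,d\nu=0,\qquad\int d_Us_U^2\,d\nu=1,\qquad\mathcal D(s)\le\theta'.$$
The map $h\mapsto\int\Pi_Uh_U\,d\nu$, composed with its adjoint, is $L$. So for matrix valued $h$,
$$\Big\|L^{-1}\int\Pi_Uh_U\,d\nu\Big\|^2\le\frac1\lambda\int\|h_U\|^2\,d\nu.\tag{5.8}$$

Put $M=L^{-1}\int s_U\Pi_U\,d\nu$. Then $(M-s_U)\Pi_U=L^{-1}\int(s_{U'}-s_U)\Pi_{U'}\Pi_U\,d\nu(U')$, and (5.8) gives
$$e_1:=\int\|(M-s_U)\Pi_U\|^2\,d\nu\le\frac{2\theta'}\lambda.$$
Also $M-M^T=\big(\int(M-s_U)\Pi_U\,d\nu\big)L^{-1}$, so that $\|M-M^T\|^2\le e_1/\lambda$ by (5.8). The symmetric part $S$ of $M$ therefore satisfies
$$e_2:=\int\|(S-s_U)\Pi_U\|^2\,d\nu\lesssim\kappa e_1\lesssim\frac{\kappa\theta'}\lambda.$$

Comparing $S$ with the $O(U)$-invariant matrix $s_U\Pi_U+\Pi_{U^\perp}S\Pi_{U^\perp}$ shows that $\mathcal E(S)\le2e_2$. Let $S_0=S-tI$ be the traceless part of $S$. Then
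$$1\le\int d_U(s_U-t)^2\,d\nu\le2e_2+2\Lambda\|S_0\|^2.$$
If $e_2\le1/4$, it follows that $\delta\le\mathcal E(S_0)/\|S_0\|^2\le8\Lambda e_2\lesssim\kappa^2\theta'$. If $e_2>1/4$, then $\delta\le3\lambda\lesssim\kappa\theta'$. Let $\theta'\downarrow\theta$. ∎

**Proof of Theorem 1.3.** Since $\Lambda\le1$, we have $\kappa^{-1}\ge\lambda\ge\max(\theta,\delta/3)$. Theorem 1.2 then gives $\Delta\gtrsim\theta^2$ and $\Delta\gtrsim\kappa^{-3}\delta\gtrsim\delta^4$. It also gives $\theta\gtrsim\kappa^{-2}\delta\gtrsim\delta^3$. The gap on the sphere lies between $\Delta$ and $\delta$, so the equivalences follow. ∎

## 6. Examples

We begin with a check against the known case. Give the coordinate plane $\{i,j\}$ the rate $w_{ij}$, where $w$ is a symmetric stochastic matrix with zero diagonal. Then $L=I$. The overlap walk moves from an edge to one of its endpoints, and then to an edge at that endpoint. The nonzero eigenvalues of its transition operator are those of $(I+w)/2$, so $\theta$ is half the gap of $w$. For the complete graph, after doubling the rates to match the time scale of [CCL], this gives $\theta=n/(n-1)$. The exact gap found there is $(n+2)/(2(n-1))$.

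Theorem 1.2 shows that such a comparison does not depend on coordinates. Suppose that collisions of bounded dimension and unit rate are attached to the vertices of a graph of bounded degree. Suppose that the overlaps $\operatorname{tr}(\Pi_U\Pi_{U'})$ are bounded below for neighbors and vanish for other distinct pairs, and that $\lambda$ is bounded below. Then $\Lambda$ is bounded, and (1.2) is comparable to the Dirichlet form of the graph. So $\Delta$ is comparable to the gap of the graph Laplacian, whatever the positions of the subspaces.

Our last example has no particle structure at all.

**Theorem 6.1.** *Fix $\varepsilon>0$. Choose $M=\lceil(\frac12+\varepsilon)n\rceil$ independent uniformly random planes in $\mathbb R^n$, and give each of them rate one. There are constants $0<c_\varepsilon\le C_\varepsilon$ such that, with probability tending to one as $n\to\infty$, the gaps on $O(n)$ and on $S^{n-1}$ both lie in $[c_\varepsilon,C_\varepsilon]$.*

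**Proof.** Write $\Pi_i=Z_i(Z_i^TZ_i)^{-1}Z_i^T$, where the $Z_i$ are independent $n\times2$ standard Gaussian matrices. With probability tending to one, $n/2\le Z_i^TZ_i\le2n$ for all $i$. Then $L$ is within a factor of two of $ZZ^T/n$, where $Z=(Z_1,\dots,Z_M)$.

With probability at least $1-2e^{-t^2/2}$, the singular values of $Z$ lie in $[\sqrt{2M}-\sqrt n-t,\ \sqrt{2M}+\sqrt n+t]$; see [DS, Theorem II.13]. Taking $t=n^{1/4}$ bounds $\lambda$ below and $\Lambda$ above, in terms of $\varepsilon$ alone.

Call two planes *adjacent* if their overlap is at least $c_1/n$. For a small absolute $c_1$, a uniformly random plane is adjacent to a given one with probability at least $0.9$. By Hoeffding's tail bound and a union bound, with probability tending to one, any two of our planes have at least $M/2$ common neighbors. Averaging over these paths of length two gives
$$M\sum_i2(s_i-\bar s)^2=\sum_{i,j}(s_i-s_j)^2\le8\sum_{i,l\ \rm adjacent}(s_i-s_l)^2\le\frac{16n}{c_1}\,\mathcal D(s).$$
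The overlap walk thus has gap at least $c_1/32$. Theorem 1.2 and (2.1) complete the proof. ∎
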